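# Lambert's Problem for N Bodies: One Direct Arc, One Eight

Claude

*Autonomous unpublished manuscript*

## Abstract

Two positions and an elapsed time determine at most one direct Keplerian arc. We extend this statement to any number of bodies with any masses (Sect. 4). In particular, exactly one three-body motion with zero angular momentum passes from a given triangle to another in a given time without an alignment, and the same holds for tetrahedra (Sect. 5). The reason is a convexity of the action with respect to the squared mutual distances (Sect. 3). This convexity also settles questions about symmetric orbits which date from 2000. The Eight of Chenciner and Montgomery is unique (Sect. 8). The minimizers which define Marchal's family $P_{12}$ are unique, and they form one continuous family from Lagrange's triangle to the Eight (Sects. 6 and 7). This proves Marchal's conjecture in its variational form. A connecting branch of solutions had been obtained with the help of a computer (see the timeline, Sect. 9). We need no numerical estimate.

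## 1. Preliminaries

The Lambert problem asks for the Keplerian arcs having given ends and a given elapsed time. Albouy (2019) calls an arc of less than one turn *direct* when its convex hull avoids the center of force. We first need a definition which makes sense for $N$ bodies.

**Terminology and notation.** The masses $m_1,\dots,m_N$ are positive, and $n=N-1$. A *configuration* in $\mathbb R^d$ is a list $q=(q_1,\dots,q_N)$ of points with $\sum m_iq_i=0$. We write $q_{ij}=q_i-q_j$, $r_{ij}=|q_{ij}|$ and $\langle p,q\rangle=\sum m_i\,p_i\cdot q_i$. The configurations in $\mathbb R^1$ form a Euclidean space $\mathcal D$ of dimension $n$. A configuration in $\mathbb R^d$ is thus a list of $d$ elements of $\mathcal D$, its *coordinates*. It is *flat* if its points span a space of dimension less than $n$. Three bodies are flat when they are collinear, four when they are coplanar.

**Definition 1.** A *path* is a configuration depending on $t\in[0,T]$, absolutely continuous, with square integrable velocity. It is *scalar* if $d=1$. Its *action* is

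$$S(q)=\int_0^T\Bigl(\frac12\|\dot q\|^2+U\Bigr)dt,\qquad U=\sum_{i<j}\frac{m_im_j}{r_{ij}}. \tag{1}$$

An *arc* is a path which has no collision on $[0,T]$ and solves Newton's equations. Its *energy* is $H=\|\dot q\|^2/2-U$.

Along an arc, consider the symmetric operator $A(t)$ of $\mathcal D$ and the linear equation defined by

$$\langle A\xi,\xi\rangle=\sum_{i<j}\frac{m_im_j}{r_{ij}^3}\,\xi_{ij}^2,\qquad \ddot\xi=-A\xi. \tag{2}$$

Newton's equations say that each coordinate of the arc solves (2). The scalar solutions of (2) form a space $\mathcal S$ of dimension $2n$, with the symplectic form $\omega(\xi,\eta)=\langle\xi,\dot\eta\rangle-\langle\dot\xi,\eta\rangle$. The values of $\omega$ on pairs of coordinates are the components of the angular momentum. The *quadratic form of the arc* is

$$Q(\xi)=\int_0^T\bigl(\|\dot\xi\|^2-\langle A\xi,\xi\rangle\bigr)dt. \tag{3}$$

We evaluate $Q$ on a path of any dimension by summing over its coordinates. On a solution of (2), $Q(\xi)=[\langle\xi,\dot\xi\rangle]_0^T$.

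**Definition 2.** An arc is *direct* if no nonzero element of $\mathcal S$ vanishes at two distinct times of $[0,T]$.

For a nonrectilinear Keplerian arc, the elements of $\mathcal S$ are the linear functions of the position. Definition 2 then requires that the angle swept out be less than $\pi$, which is the usual condition.

**Lemma 1 (Jacobi).** An arc is direct if and only if $Q(\eta)>0$ for each nonzero path $\eta$ vanishing at $0$ and at $T$.

**Proof.** If a solution vanishes at $t_1$ and $t_2$, replacing it by zero outside $[t_1,t_2]$ gives a path with $Q=0$. Conversely, the least Dirichlet eigenvalue of $-d^2/dt^2-A$ on $[0,t]$ is continuous in $t$ and positive for small $t$. On a direct arc it never vanishes. ∎

The action is weakly lower semicontinuous. It therefore has a minimizer in any class defined by closed conditions on the ends, provided that the class contains a path of finite action and that a bound on $\int\|\dot q\|^2dt$ bounds $q$. We will also use the following result (Marchal 2002; complete proofs are in Chenciner 2002 and in Ferrario and Terracini 2004).

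**Marchal's theorem.** If $d\ge2$, a path which minimizes the action among the paths in $\mathbb R^d$ with the same ends and the same $T$ has no collision in $]0,T[$.

## 2. The statements

**Theorem 1.** (i) A direct arc has a strictly smaller action than any other path with the same ends and the same $T$, even a path drawn in a space of higher dimension. In particular, at most one direct arc joins two given configurations in a given time.

(ii) If two configurations in $\mathbb R^{2N-2}$ do not lie in a common hyperplane, then for each $T>0$ exactly one direct arc joins them.

**Remark 1.** For $N=2$, statement (ii) is the part of the theorem of Simó (1973) which concerns the direct arc. Existence requires some hypothesis. A direct arc joining two opposite configurations would satisfy $q(T-t)=-q(t)$ by uniqueness, and would have a total collision.

When the angular momentum is zero, existence and uniqueness both hold in dimension $N-1$. This covers three bodies in the plane and four bodies in space.

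**Theorem 2.** Let $N\ge3$. Prescribe $T>0$ and the mutual distances of two nonflat configurations. Up to an isometry, there is exactly one arc in $\mathbb R^{N-1}$ which has zero angular momentum, is never flat, and has the prescribed distances at times $0$ and $T$. This arc is direct. It minimizes the action among the paths of any dimension whose ends have these distances.

**Theorem 3.** In Theorem 1 (ii), and in Theorem 2 when the two lists of distances differ, we may prescribe an energy $H\ge0$ instead of the time $T$. There is again exactly one arc. It minimizes $S+HT$ among the paths of any duration.

We pass to three bodies of unit mass. Let $\sigma_0$ exchange bodies 1 and 2, and let $\sigma_1$ exchange bodies 2 and 3. These are two reflections of the plane $\mathcal D$. Note that $\sigma_0\xi=-\xi$ means that body 3 is at the midpoint of the other two.

**Definition 3.** The spaces $X$, $Y$, $Z$ of scalar paths, and the space $V_u$ of paths in the plane $\mathbb C$, are defined by the conditions

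$$\begin{array}{lll}
X:&\sigma_0x(0)=x(0),&\sigma_1x(T)=x(T),\\
Y:&\sigma_0y(0)=-y(0),&\sigma_1y(T)=-y(T),\\
Z:&\sigma_0z(0)=-z(0),&\sigma_1z(T)=z(T),\\
V_u:&\sigma_0\bar h(0)=h(0),&\sigma_1\bar h(T)=e^{-2iu}h(T).
\end{array}$$

Thus $V_0=X+iY$. *Marchal's class* is the set $\mathcal P_u=V_u\times Z$ of paths $(h,z)$ in $\mathbb C\times\mathbb R=\mathbb R^3$.

A path of $\mathcal P_u$ starts from a triangle symmetric about the horizontal axis $Ox$, which carries body 3. It ends at a triangle symmetric about a vertical plane, which carries body 1 and makes the angle $u$ with $Ox$.

Chenciner and Montgomery (2000) minimize the action among the planar paths which start with body 3 at the midpoint and end with $r_{12}=r_{13}$. After a rotation, such a path is a pair $(y,z)\in Y\times Z$. A minimizer extends to a solution of period $12T$ by the rules

$$(y,z)(-t)=-\sigma_0(y,z)(t),\qquad (y,z)(2T-t)=\sigma_1(-y,z)(t). \tag{4}$$

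They prove that the three bodies then follow one eight-shaped curve. Let us call *choreography* any loop such that $q(t+4T)=\sigma_0\sigma_1q(t)$.

**Theorem 4.** (i) The problem of Chenciner and Montgomery has exactly one minimizer up to isometry. We call it *the Eight*.

(ii) Up to the signs of $y$ and $z$, the Eight is the only collision-free solution satisfying (4) which is flat only at the multiples of $2T$.

(iii) Up to isometry and time shift, the Eight is the only minimizer of the action over a period in each of these larger classes:

- (a) the choreographies in $\mathbb R^d$, $d\ge2$, such that $q(-t)=-\sigma_0q(t)$;
- (b) the planar choreographies such that $(y,z)(t+6T)=(y,-z)(t)$.

**Theorem 5.** For each $u\in[0,\pi/6]$ the action has exactly one minimizer $(h,z)$ in $\mathcal P_u$, up to the signs of $h$ and $z$. It is an arc. With a suitable choice of signs it depends continuously on $u\in[0,\pi/6]$, and analytically on $u\in[0,\pi/6[$. At $u=\pi/6$ it is Lagrange's equilateral triangle, rotating in the horizontal plane. At $u=0$ it is the Eight, in the vertical plane $Oyz$. For the other values of $u$ it lies in no fixed plane.

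**Remark 2.** These minimizers extend by reflections to solutions which are choreographies in a frame rotating with angular velocity $u/T$. They are the family $P_{12}$ of Marchal (2000). Minimization gave a solution for each $u$. It did not show that the minimizer never jumps, nor that it is planar at $u=0$.

## 3. The squared distances and the fundamental identity

The action is not convex on the paths of a given space. But we can average two paths by placing them in orthogonal spaces.

**Lemma 2.** Let $p$ and $p'$ be paths of finite action in $\mathbb R^d$ and $\mathbb R^{d'}$. The action of the path $(p,p')/\sqrt2$ in $\mathbb R^{d+d'}$ is at most $(S(p)+S(p'))/2$. Equality holds only if $p$ and $p'$ have the same mutual distances at all times.

**Proof.** The kinetic energies are averaged, and so are the squared distances. The function $s\mapsto s^{-1/2}$ is strictly convex. ∎

We will mostly use the corresponding tangent inequality, with its exact remainder.

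**Lemma 3.** Let $q$ be an arc, with distances $r_{ij}$ and quadratic form $Q$. Let $p$ be a path of any dimension on the same interval, with distances $\rho_{ij}$. Then

$$S(p)-S(q)=\frac{Q(p)-Q(q)}2+R(p), \tag{5}$$

where

$$R(p)=\sum_{i<j}m_im_j\int_0^T\frac{(\rho_{ij}-r_{ij})^2(\rho_{ij}+2r_{ij})}{2\rho_{ij}r_{ij}^3}\,dt.$$

We have $R(p)\ge0$, with equality only if $p$ and $q$ have the same distances at all times.

**Proof.** By (1) and (3),

$$S(p)=\frac{Q(p)}2+\sum_{i<j} m_im_j\int_0^T\Bigl(\frac1{\rho_{ij}}+\frac{\rho_{ij}^2}{2r_{ij}^3}\Bigr)dt.$$

Subtract the same formula written for $q$, and use

$$\frac1\rho+\frac{\rho^2}{2r^3}-\frac3{2r}=\frac{(\rho-r)^2(\rho+2r)}{2\rho r^3}. \tag{6}$$

∎

So an arc which minimizes its own quadratic form in a class of paths also minimizes the action in this class.

## 4. A short proof of Theorem 1

Let $q$ be a direct arc and $p=q+\eta$ another path with the same ends. Since $q$ solves (2) and $\eta$ vanishes at both ends, an integration by parts gives $Q(p)=Q(q)+Q(\eta)$. Lemmas 1 and 3 give $S(p)>S(q)$. This is (i).

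To prove (ii), we embed $\mathbb R^{2n}$ in $\mathbb R^{2n+1}$ and minimize the action in the larger space, with the given ends. Each end spans a space of dimension $n$, so it has no collision. By Marchal's theorem a minimizer $q$ is an arc.

Consider the linear map $\mathcal S\to\mathcal D\times\mathcal D$, $\xi\mapsto(\xi(0),\xi(T))$. By hypothesis, it sends the first $2n$ coordinates of $q$ to independent vectors. It is therefore bijective. The last coordinate of $q$ vanishes at both ends, so it vanishes identically, and $q$ is an arc in $\mathbb R^{2n}$.

Now replace this last coordinate by $\varepsilon\eta$, where $\eta$ vanishes at both ends. The action changes by $\varepsilon^2Q(\eta)/2+o(\varepsilon^2)$. Hence $Q(\eta)\ge0$. If $Q(\eta)=0$, then $\eta$ minimizes $Q$, so it solves (2), and it is zero by the bijectivity above. By Lemma 1 the arc is direct. ∎

**Remark 3.** Under the hypothesis of (ii), the coordinates of any arc with the given ends form a basis of $\mathcal S$. Such an arc is thus direct exactly when no two of its configurations lie in a common hyperplane.

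## 5. Arcs which are never flat

### 5.1 Proof of Theorem 2

Consider a solution in $\mathbb R^n$, on an interval where it is not flat. Its coordinates form a basis of $\mathcal D$ at each time. So there is a unique operator $W(t)$ of $\mathcal D$ such that each coordinate satisfies $\dot\xi=W\xi$. Equation (2) gives $\dot W+W^2+A=0$. The angular momentum is zero if and only if $W$ is symmetric. In this case, for any scalar path $\xi$,

$$\|\dot\xi\|^2-\langle A\xi,\xi\rangle=\|\dot\xi-W\xi\|^2+\frac d{dt}\langle W\xi,\xi\rangle. \tag{7}$$

**Uniqueness.** Let $q$ be an arc as in the statement. By (7) and Lemma 1, it is direct. Let $p$ be a path of any dimension whose ends have the prescribed distances. Each quadratic form on $\mathcal D$ is a linear combination of the forms $\xi_{ij}^2$. Hence $\langle Wp,p\rangle$ is a linear combination of the squared distances of $p$, and at both ends it equals $\langle Wq,q\rangle$. By (5) and (7),

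$$S(p)-S(q)=\frac12\int_0^T\|\dot p-Wp\|^2dt+R(p)\ \ge\ 0.$$

If equality holds, each coordinate of $p$ solves $\dot\xi=W\xi$. Then $p$ is the image of $q$ by a constant linear map. This map preserves the edge lengths of the simplex $q(0)$, so it is an isometry. Two arcs as in the statement are both minimizers, and are consequently isometric.

**Existence.** Minimize the action among the paths in $\mathbb R^n$ whose ends have the prescribed distances. By Marchal's theorem a minimizer is an arc. Its angular momentum is zero, because the final configuration is free to rotate.

Suppose it is flat at a time $t_1\in\,]0,T[$. After a rotation, one coordinate vanishes at $t_1$. Changing the sign of this coordinate for $t>t_1$ gives another minimizer, which must also be smooth. So the derivative of the coordinate vanishes at $t_1$ as well. By (2) the coordinate is identically zero, whereas the ends are not flat. ∎

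### 5.2 Proof of Theorem 3

Let $q$ be an arc given by Theorem 1 or 2, of duration $T$ and energy $H\ge0$. Put $B=\int_0^TU\,dt$. Then $Q(q)=2HT+B$ and $S(q)=HT+2B$.

Let $p$ be a path with the same boundary data and with duration $\tau T$. Put $\tilde p(t)=p(\tau t)$. We showed in both cases that $Q(\tilde p)\ge Q(q)$. Identity (6), with $\tau^{2/3}r$ in place of $r$, gives

$$\frac\tau\rho\ \ge\ \frac{3\tau^{1/3}}{2r}-\frac{\rho^2}{2\tau r^3}.$$

Hence $S(p)\ge Q(\tilde p)/(2\tau)+3\tau^{1/3}B/2$, and

$$S(p)+H\tau T\ \ge\ HT\Bigl(\tau+\frac1\tau\Bigr)+\frac B2\Bigl(\frac1\tau+3\tau^{1/3}\Bigr).$$

The right-hand side is least at $\tau=1$ only, where it equals $S(q)+HT$. So $q$ minimizes $S+HT$. Two such arcs with the same energy have the same duration, and Theorem 1 or 2 identifies them.

For the existence, let $s(T)$ be the minimal action in time $T$. Rescaling the time shows that $s$ is continuous. It tends to infinity as $T\to0$, since the ends differ. It also does as $T\to\infty$, since a bounded action would imply $\|q\|=O(\sqrt T)$ and thus $\int U\,dt\ge c\sqrt T$ for some $c>0$. Choose $T$ minimizing $s(T)+HT$, and let $K$ and $B$ be the integrals of the kinetic energy and of $U$ on the corresponding arc. The function $K/\tau+\tau B+H\tau T$ is least at $\tau=1$. So $K-B=HT$, and the arc has energy $H$. ∎

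### 5.3 A consequence

For $N=3$, the next statement is due to Montgomery (2007).

**Proposition 1.** Let $N\ge3$. Consider a maximal solution in $\mathbb R^{N-1}$ with negative energy and zero angular momentum, which is never flat. Its interval of definition is bounded, and at each end it tends to a configuration with a collision. If both collisions are total, it is the homothetic motion of a regular simplex.

**Proof.** Apply (7) to $\xi=\varphi v$, where $\varphi$ is a function with compact support, and sum over the vectors $v$ of an orthonormal basis of $\mathcal D$. We get

$$\int\varphi^2\sum_{i<j}\frac{m_i+m_j}{r_{ij}^3}\,dt\ \le\ n\int\dot\varphi^2dt.$$

As $U\ge-H>0$, the sum on the left has a positive lower bound. So the interval is bounded, say $]0,T[$. By approximation we may take $\varphi=(t(T-t))^{3/4}$. Hölder's inequality then shows that $t(T-t)r_{ij}^{-2}$ is integrable. Hence $t(T-t)\|\ddot q\|$ and $\|\dot q\|$ are integrable, and $q$ has a limit at each end. These limits have collisions, since the solution is maximal.

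Suppose both limits are zero. Let $c$ be any path of finite action which vanishes at $0$ and at $T$. On $[\delta,T-\delta]$, consider the uniform rectilinear motion from $q(\delta)$ to $q(T-\delta)$, and adjoin to it, in new dimensions, the path $c$ reparametrized linearly. By Theorem 2, the action of $q$ on this interval is at most that of the new path. Letting $\delta\to0$ gives $S(q)\le S(c)$.

Thus $q$ minimizes the action among the paths of any dimension which vanish at both ends. The same argument applies to the homothetic regular simplex with the same $T$. By Lemma 2 both solutions have the same distances. By Theorem 2, applied to the subintervals, they are isometric. ∎

## 6. Marchal's class with extra dimensions

From now on there are three unit masses, and $0\le u\le\pi/6$. Let $\mathcal P_u^k=V_u^k\times Z^k$. Its elements are paths in $\mathbb C^k\times\mathbb R^k$, with *components* $h^1,\dots,h^k,z^1,\dots,z^k$. When $Q\ge0$ on a space of paths, its *kernel* in this space is the subspace where $Q=0$.

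**Lemma 4.** Let $q\in\mathcal P_u^k$ be an arc such that $Q(q)=0$, and $Q\ge0$ on $V_u$ and on $Z$. Then $S(p)\ge S(q)$ for each $l$ and each $p\in\mathcal P_u^l$. Equality holds if and only if $p$ has the same distances as $q$ and its components belong to the kernels. The same is true if $Z$ is omitted throughout.

**Proof.** This is (5). ∎

### 6.1 Lagrange's triangle

**Lemma 5.** Let $\beta:[0,T]\to\mathbb C$ have square integrable derivative, with $\beta(0)\in\mathbb R$ and $\beta(T)\in e^{i\theta}\mathbb R$, where $|\theta|\le\pi/2$. Then

$$\int_0^T|\dot\beta|^2dt\ \ge\ \frac{\theta^2}{T^2}\int_0^T|\beta|^2dt.$$

If $|\theta|<\pi/2$, equality holds only for the real multiples of $e^{i\theta t/T}$.

**Proof.** The function $f=e^{-i\theta t/T}\beta$ is real at both ends. Extend it by $f(-t)=\bar f(t)$, with period $2T$. Its Fourier coefficients $c_k$ are real, and $\beta=\sum c_ke^{i(\theta+k\pi)t/T}$. Apply Parseval's identity. ∎

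Put $j=e^{2i\pi/3}$ and $E=(j,j^2,1)/\sqrt3$. Then $\sigma_0\bar E=E$ and $\sigma_1\bar E=jE$. A planar path can be written $h=\alpha E+\beta\bar E$, with $\|h\|^2=|\alpha|^2+|\beta|^2$. It belongs to $V_u$ exactly when $\alpha$ and $\beta$ satisfy the conditions of Lemma 5, with the respective angles $u+\pi/3$ and $u-\pi/3$. A path of $Z$ joins the lines of $\mathcal D$ spanned by $(1,-1,0)$ and by $(2,-1,-1)$, whose angle is $\pi/6$. In particular, on $V_u$ and on $Z$ the kinetic integral bounds the path.

The *Lagrange arc* of $V_u$ is

$$\ell_u(t)=r\,e^{-i\nu t}\bar E,\qquad \nu=\frac{\pi/3-u}T,\qquad r^3=\frac3{\nu^2}.$$

It is an equilateral triangle of side $r$, along which $A$ is the multiplication by $\nu^2$. Lemma 5 gives the following.

**Lemma 6.** The quadratic form of $\ell_u$ vanishes on $\ell_u$ and is nonnegative on $V_u$. If $u<\pi/6$, it takes negative values on $Z$. If $u=\pi/6$, it is nonnegative on $Z$, and its kernels in $V_u$ and in $Z$ are lines.

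### 6.2 An arc to which Lemma 4 applies

**Lemma 7.** There is an arc $q\in\mathcal P_u^9$ whose quadratic form is nonnegative on $V_u$ and on $Z$, and vanishes on each component of $q$. Some component $h^a$ is nonzero. If $u<\pi/6$, some component $z^a$ is nonzero.

**Proof.** Let $q$ minimize the action in $\mathcal P_u^9$. By Marchal's theorem its components solve (2) on $]0,T[$. The complex solutions of (2) form a real vector space of dimension 8, so the nine $h^a$ are linearly dependent over $\mathbb R$. A real orthogonal matrix acting on the index $a$ preserves the class and the action. We may thus assume that $h^9=0$, and likewise that $z^9=0$.

Replace one of these two components by $\varepsilon\eta$, with $\eta\in V_u$ or $\eta\in Z$. The action cannot decrease, which reads

$$\sum_{i<j}\int_0^T\frac2{\varepsilon^2}\Bigl(\frac1{r_{ij}}-\frac1{(r_{ij}^2+\varepsilon^2|\eta_{ij}|^2)^{1/2}}\Bigr)dt\ \le\ \int_0^T\|\dot\eta\|^2dt.$$

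Letting $\varepsilon\to0$, Fatou's lemma gives $Q(\eta)\ge0$. With $\eta=\ell_u$, this shows that each $r_{ij}^{-3}$ is integrable. A collision at an end $t_0$ would give $r_{ij}=O(|t-t_0|^{1/2})$, since the velocity is square integrable, and $r_{ij}^{-3}$ would not be integrable. So $q$ is an arc.

Multiply one component $\xi$ by $\lambda$. The derivative of the action at $\lambda=1$ is $Q(\xi)$, which is therefore zero.

If all the $h^a$ were zero, bodies 2 and 3 would collide at time $T$. Suppose all the $z^a$ are zero. We have $S(q)\le S(\ell_u)$. By Lemma 4 without $Z$, applied to $\ell_u$, the arcs $q$ and $\ell_u$ have the same distances, and thus the same quadratic form. This form is nonnegative on $Z$, so $u=\pi/6$ by Lemma 6. ∎

## 7. Back to three dimensions: proof of Theorem 5

### 7.1 A rearrangement

An element of the kernel of $Q$ in one of our spaces minimizes $Q$ there. It solves (2), and at each end its velocity is orthogonal to the subspace of allowed positions. We call these the *natural boundary conditions*.

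**Lemma 8.** If the quadratic form of an arc is nonnegative on $Z$, it is positive on the nonzero elements of $X$.

**Proof.** Describe a scalar path by $a=(\xi_3-\xi_2)/2$ and $b=\xi_1-(\xi_2+\xi_3)/2$. Then

$$\xi_{32}=2a,\qquad \xi_{12}=b+a,\qquad \xi_{13}=b-a,\qquad \|\dot\xi\|^2=2\dot a^2+\tfrac23\dot b^2.$$

Both $X$ and $Z$ require $a(T)=0$. The initial condition is $b(0)=-a(0)$ in $X$, and $b(0)=3a(0)$ in $Z$. To $x=(a,b)\in X$ we associate the path $x^*\in Z$ defined by

$$a^*(t)=\int_t^T|\dot a|\,ds,\qquad b^*(t)=3a^*(0)+\int_0^t|\dot b|\,ds.$$

Both paths have the same kinetic energy. Moreover $|a|\le a^*\le a^*(0)$ and $|b|\le b^*-2a^*(0)$, so that

$$|b\pm a|\ \le\ b^*-a^*\ \le\ b^*+a^*.$$

Each mutual distance of $x^*$ is thus at least the corresponding distance of $x$. Consequently $Q(x)\ge Q(x^*)\ge0$.

If $Q(x)=0$, comparing the distances between bodies 1 and 2 gives $a^*=0$. Then $x(0)=0$, and $x$ belongs to the kernels in $X$ and in $Z$. Its initial velocity is orthogonal to two distinct lines of the plane $\mathcal D$, so it is zero. By (2), $x=0$. ∎

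### 7.2 The kernels are lines

**Lemma 9.** Let $0\le u<\pi/6$. For the arc of Lemma 7, the kernels of $Q$ in $V_u$ and in $Z$ both have real dimension one. If $u=0$, the first is contained in $iY$.

**Proof.** We define two involutions of the 4-dimensional space $\mathcal S$. The first, $J_0$, acts on the position and velocity at time $0$ by $(\xi,\dot\xi)\mapsto(\sigma_0\xi,-\sigma_0\dot\xi)$. The second, $J_1$, acts at time $T$ by $(\xi,\dot\xi)\mapsto(\sigma_1\xi,-\sigma_1\dot\xi)$. Both change the sign of $\omega$. Hence their eigenspaces are isotropic, and $M=J_1J_0$ is symplectic. Recall that the generalized eigenspaces of a symplectic map for the eigenvalues $1$ and $-1$ are symplectic subspaces.

Definition 3 and the natural boundary conditions give, for the elements of the kernels,

$$\begin{array}{llll}
\text{in }V_u:&J_0h=\bar h,&J_1\bar h=e^{-2iu}h,&Mh=e^{-2iu}h,\\
\text{in }Y:&J_0y=-y,&J_1y=-y,&My=y,\\
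\text{in }Z:&J_0z=-z,&J_1z=z,&Mz=-z.
\end{array} \tag{8}$$

By Lemma 7, the kernels in $V_u$ and in $Z$ are not zero.

Suppose $u>0$. Then $M$ has the two nonreal eigenvalues $e^{\pm2iu}$, and the eigenvalue $-1$ with even multiplicity. As $\mathcal S$ has dimension 4, the first two are simple and the last is double. The kernel in $V_u$ lies in a complex line. It is a real line, because the condition $J_0h=\bar h$ cannot hold for both $h$ and $ih$ when $h\ne0$. The kernel in $Z$ is isotropic in a symplectic plane, so it is a line.

Suppose $u=0$. By Lemma 8, the kernel in $V_0=X+iY$ is $i$ times the kernel in $Y$. Now $1$ and $-1$ are both eigenvalues of $M$, so both are double. Each kernel is isotropic in a symplectic plane, and is a line. ∎

### 7.3 Uniqueness

Let $u<\pi/6$. By Lemma 9 the components $h^a$ are real multiples of one path, and so are the $z^a$. After two orthogonal transformations, the arc of Lemma 7 is an element $(h,z)$ of $\mathcal P_u$, with $h\ne0$ and $z\ne0$.

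By Lemma 4 it is a minimizer, and any minimizer in $\mathcal P_u$ is of the form $(\lambda h,\mu z)$, with the same distances. Since $z_{23}(T)=0$, the distance $r_{23}(T)$ gives $\lambda^2=1$. Then $\mu^2=1$.

If $u>0$, the vectors $h$, $\bar h$ and $z$ belong to distinct eigenvalues of $M$. The three real coordinates are thus independent, and the arc lies in no fixed plane.

If $u=0$, then $h=iy$ with $y\in Y$. The minimizers in $\mathcal P_0$ are therefore the minimizers in $Y\times Z$. *This proves Theorem 4 (i), and shows that the minimizer at $u=0$ is the Eight.*

If $u=\pi/6$, Lemmas 4 and 6 apply to $\ell_u$. The same comparison of distances leaves only the minimizers $(\pm\ell_u,0)$.

### 7.4 Dependence on the angle

The substitution $h=e^{iut/T}\tilde h$ identifies each $\mathcal P_u$ with the Hilbert space $\mathcal P_0$. The action becomes a function of $u$ and of the path, analytic near any path without collision.

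Let $u_k\to u$, and choose a minimizer for each $u_k$. This sequence is bounded. Comparison with a minimizer at $u$, together with lower semicontinuity, shows that the minimal actions converge and that any weak limit is a minimizer at $u$. The kinetic and potential integrals are separately lower semicontinuous, so each converges, and the convergence is strong. The minimizer is thus continuous up to signs.

Let $u<\pi/6$. By (5), the second derivative of the action at the minimizer $q$, in the direction $\eta\in\mathcal P_u$, is

$$Q(\eta)+3\sum_{i<j}\int_0^T\frac{(q_{ij}\cdot\eta_{ij})^2}{r_{ij}^5}\,dt.$$

If it vanishes, then $\eta=(\lambda h,\mu z)$ and $\lambda|h_{ij}|^2+\mu z_{ij}^2=0$ identically. As in Sect. 7.3, this gives $\lambda=0$ and then $\mu=0$. The Hessian is a compact perturbation of the kinetic form, so it is invertible.

By the implicit function theorem, each of the four minimizers continues as a locally unique analytic branch of critical points. By the continuity just proved, these branches consist of the minimizers. We follow one of them on the whole of $[0,\pi/6[$. As $u\to\pi/6$, it approaches the set of the two points $(\pm\ell_{\pi/6},0)$, and hence tends to one of them. ∎

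## 8. The Eight: end of the proof of Theorem 4

Let $e=(y,z)$ be the Eight. Its quadratic form is positive on $X$, and its kernels in $Y$ and $Z$ are spanned by $y$ and $z$. By Lemma 4, *the Eight minimizes the action among the paths of any dimension each of whose coordinates belongs to $X$, to $Y$ or to $Z$.*

### 8.1 Proof of (ii)

We first check that $e$ is not flat on $]0,T]$. Suppose a combination $w$ of $y$ and $z$ vanishes at $t_1\in\,]0,T]$. Replace it by zero after $t_1$. The resulting path belongs to $Y$ and to $Z$, and $Q$ vanishes on it. By (8) it is zero, and so $w=0$. But $y$ and $z$ are independent, again by (8).

Conversely, consider a solution as in the statement, and its restriction $q=(y',z')$ to $[0,T]$. By (4) it belongs to $Y\times Z$ and satisfies the natural boundary conditions. In particular its angular momentum is zero, and its quadratic form satisfies $Q(q)=0$. Formula (7) holds on $]0,T]$. By Lemmas 8 and 4, it is enough to prove that $Q\ge0$ on $Y$ and on $Z$.

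Let $\xi$ belong to $Y$ or to $Z$. The vectors $y'(0)$ and $z'(0)$ span the line which contains $\xi(0)$. By density, we may assume that near $t=0$ the path $\xi$ coincides with a constant combination $w$ of $y'$ and $z'$. Then $\langle W\xi,\xi\rangle=\langle\dot w,w\rangle$, which tends to zero as $t\to0$. At time $T$, the vector $\xi$ is a multiple of $y'$ or of $z'$, which are orthogonal to their velocities. So $\langle W\xi,\xi\rangle=0$ there too. Integrating (7) gives $Q(\xi)\ge0$. ∎

### 8.2 Proof of (iii)

By (4), the Eight belongs to both classes. In both, the action over a period is six times the action on $[0,2T]$. Let $q$ be a loop of finite action in one of the classes. We fold it by setting, for $t\in[0,T]$,

$$q^*(t)=\sigma_1q(2T-t),\qquad q^\pm=\frac{q\pm q^*}2.$$

Then $\sigma_1q^\pm(T)=\pm q^\pm(T)$.

In case (a), the symmetries give $\sigma_0q(0)=-q(0)$ and $q(2T)=-\sigma_0\sigma_1\sigma_0q(2T)$. Since $\sigma_0\sigma_1\sigma_0=\sigma_1\sigma_0\sigma_1$, the second relation reads $\sigma_0q^*(0)=-q^*(0)$. So the coordinates of $q^+$ belong to $Z$ and those of $q^-$ to $Y$.

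In case (b), write $q=(y',z')$. The function $z'_3$ is changed into its opposite after a time $6T$, so we can shift the time to have $z'_3(0)=0$. The symmetries give $q(t+2T)=\sigma_1\sigma_0(y',-z')(t)$. Hence $q^*(0)=(\sigma_0y'(0),z'(0))$, and

$$y'^+\in X,\qquad y'^-\in Y,\qquad z'^+\in Z,\qquad z'^-\in Y.$$

The path $p=(q^+,q^-)$ is isometric to $(q,q^*)/\sqrt2$. In both cases Lemmas 2 and 4 give

$$S(q)+S(q^*)\ \ge\ 2S(p)\ \ge\ 2S(e),$$

and the left-hand side is the action of $q$ on $[0,2T]$. So the Eight is a minimizer.

Suppose that equality holds. Then $q$, $p$ and $e$ have the same distances on $[0,T]$. The coordinates of $q^+$ are multiples of $z$, and those of $q^-$ are multiples of $y$. Since $e^+=(0,z)$ and $e^-=(y,0)$, there is a linear map $L$ such that $q=Le$ on $[0,2T]$. It preserves the sides of a nonflat triangle, so it is an isometry. In case (b) we also have $y'^+=0$, so $L$ is triangular, hence diagonal. In both cases $Le$ has the symmetries of the class, and $q=Le$ at all times. ∎

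## 9. A timeline

Here are the earlier results on which we build, or which are closest to ours.

**1761.** Lambert publishes his theorem on the elapsed time. He also writes to Euler that two radii, the chord and the time determine an orbit (see Albouy 2019, remark 8).

**1941.** Wintner, §253, discusses when a Keplerian arc minimizes the action at fixed energy. Theorem 3 concerns the same question for $N$ bodies and $H\ge0$.

**1973.** Simó proves existence and uniqueness for the Keplerian arcs of less than one turn, in each sense of rotation. Albouy and Ureña (2020) give other proofs.

**1981.** Benguria, Brezis and Lieb prove the uniqueness of a ground state by using the convexity of an energy with respect to the square of the unknown function. Lemma 2 is a mechanical relative of this argument.

**1998.** Albouy and Chenciner describe the $N$-body problem through Gram matrices, without fixing the dimension. They call $A$ the Wintner–Conley endomorphism. Our setting, including the role of the dimensions $N-1$ and $2N-2$, is theirs.

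**2000.** Chenciner and Montgomery prove the existence of the Eight, found numerically by Moore (1993). Marchal introduces the family $P_{12}$ and conjectures that it joins Lagrange's triangle to the Eight.

**2002.** Marchal explains why minimizers avoid collisions. Chenciner reports that the minimizers in $\mathcal P_u$ have no collision and are not horizontal for $u<\pi/6$. Their uniqueness, their continuity and their planarity at $u=0$ remain unproved.

**2003.** Chenciner lists open questions about the Eight, among them its uniqueness and the comparison of the classes in Theorem 4 (iii). Kapela and Zgliczyński prove with a computer that the numerical Eight exists and is locally unique. Such a local result does not identify it with a minimizer.

**2003.** Burer and Monteiro solve convex problems on positive semidefinite matrices by factoring the unknown matrix, and test optimality by adding a zero column. Our extra coordinates, in Sects. 4 and 6.2, play the role of this column.

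**2007.** Montgomery proves the case $N=3$ of Proposition 1. In 2019 he proves that bounded motions of $N$ bodies in $\mathbb R^{N-1}$ with zero angular momentum become flat repeatedly. Tsygvintsev (2023) studies the alignments of three bodies through a matrix Riccati equation, as we do in Sect. 5.

**2008.** Barutello, Ferrario and Terracini classify the symmetry groups of the planar three-body problem and compare the two dihedral groups which produce an eight. We claim no priority for the reduction of the planar case of Theorem 4 (iii a) to the problem of Chenciner and Montgomery.

**2018.** Moeckel, Montgomery and Sánchez Morgado study the free time minimizers of the three-body problem and their relation with Lagrange's configuration. That a minimizer avoids alignments, by the reflection used in Sect. 5.1, is a standard argument. The new part of Theorem 2 is the converse, with the uniqueness.

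**2024.** Calleja, García-Azpeitia, Hénot, Lessard and Mireles James prove with a computer that a branch of solutions with the symmetries of $P_{12}$ joins Lagrange's triangle to a figure eight. This settles Marchal's conjecture as a statement about solutions. Theorem 5 settles it as a statement about minimizers, and gives a proof of the connection which needs no computer.

## 10. Final comments

### 10.1 What the convexity does not give

Lemma 2 raises the dimension. A conclusion in the plane or in space needs a second argument, which brings the dimension down. We used two: a zero angular momentum in Theorem 2, and a count of eigenvalues in Lemma 9. Without such an argument a minimizer need not be direct, and we do not claim that it is unique. We say nothing about the indirect arcs. The restriction $H\ge0$ in Theorem 3 is natural, since two direct elliptic arcs of the Kepler problem may have the same ends and the same energy.

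### 10.2 Geometry or dynamics

Albouy (2019) asks whether Lambert's theorem belongs to geometry or to dynamics. For the uniqueness of the direct arc the answer is short. The proofs of Theorems 1 (i) and 2 use no conic section and no formula for the elapsed time. Their uniqueness statements follow from two facts: placing two motions in orthogonal spaces adds their kinetic energies and their squared distances, and Newton's potential is a convex function of these squared distances.
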